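\documentclass[10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\newtheorem{df}[lma]{Definition}
\newtheorem{rem}[lma]{Remark}
\newtheorem{eg}[lma]{Example}
\newtheorem{nota}[lma]{Notation}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ot}{\mathcal{O}_2}
\newcommand{\OI}{\mathcal{O}_\infty}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
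\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\ideal}{ideal}

\title{Classification of circle actions without freeness assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all circle actions on separable nuclear $C^*$-algebras, after tensoring with the trivial action on $\Ot\otimes\K$. No Rokhlin property, outerness or simplicity is assumed. A complete invariant for cocycle conjugacy is the system of primitive ideal spaces of the crossed products by the closed subgroups of the circle. For unital algebras, marking one ideal gives a classification up to conjugacy. By duality, we also classify all single automorphisms.

These results are deduced from a classification of all $\Ot$-absorbing actions of a second countable compact group on separable nuclear $C^*$-algebras. Adding a relative form of equivariant $KK$-theory to the invariant, we classify all $\OI$-absorbing actions as well.
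\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Abstract classification theorems for group actions on $C^*$-algebras have so far relied on some form of freeness. Izumi \cite{Izu} used the Rokhlin property for finite groups. Hirshberg and Winter \cite{HW} extended this property to compact groups, and Gardella \cite{Gar2} classified Rokhlin actions of the circle on Kirchberg algebras. Gabe and Szab\'o \cite{GS} replaced the Rokhlin property by isometric shift-absorption, and classified the amenable actions on Kirchberg algebras with this property by equivariant $KK$-theory. Under the same dynamical hypotheses, Pagliero and Szab\'o \cite{PS} showed that an $\Ot$-absorbing action on a separable, stable, nuclear $C^*$-algebra is determined by the induced action on the primitive ideal space.

For compact groups, these hypotheses are restrictive. An action on a Kirchberg algebra is isometrically shift-absorbing exactly when it is faithful and minimal and its fixed point algebra is a Kirchberg algebra; see \cite{Izu2}. This excludes every action with non-simple crossed product. For von Neumann algebras, in contrast, Jones and Takesaki \cite{JT} classified all actions of compact abelian groups on semifinite injective factors.

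In \cite{Gar}, Gardella studied Rokhlin actions of the circle through their restrictions to finite subgroups, with classification as the goal. He showed that such actions are generic on $\Ot$-absorbing algebras, and that the finite subgroups alone do not detect the Rokhlin property. We prove that restrictions to closed subgroups do yield a complete invariant in the $\Ot$-absorbing case, and that no freeness is needed.

Let $\alpha$ be a circle action on $A$. For every closed subgroup $H\subseteq\T$, the group $\T\times\Z$ acts on $A\rtimes_\alpha H$: the first factor through $\alpha$, and the second through the dual action. For $H\subseteq K$, ideals of $A\rtimes_\alpha H$ can be induced to $A\rtimes_\alpha K$.

\begin{thm*}
Let $\alpha$ and $\beta$ be circle actions on separable nuclear $C^*$-algebras $A$ and $B$. The following are equivalent.
\begin{enumerate}
\item The actions $\alpha\otimes\id_{\Ot\otimes\K}$ and $\beta\otimes\id_{\Ot\otimes\K}$ are cocycle conjugate.
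\item There are $(\T\times\Z)$-equivariant homeomorphisms
\[\Prim(A\rtimes_\alpha H)\to\Prim(B\rtimes_\beta H),\qquad H\subseteq\T\text{ closed},\]
which are compatible with induction of ideals.
\end{enumerate}
\end{thm*}

This is Theorem~\ref{thm:circle}, which also classifies the actions $\alpha\otimes\id_{\Ot}$ on unital algebras up to conjugacy. It gives a classification of arbitrary automorphisms (Corollary~\ref{cor:aut}). It also shows that $\alpha\otimes\id_{\Ot}$ has the Rokhlin property if and only if the dual action on every $\Prim(A\rtimes_\alpha H)$ is trivial (Corollary~\ref{cor:Rok}).

Most of the argument works for any second countable compact group $G$. The invariant is then less explicit: it is the assignment to each unital $G$-algebra $D$ of the ideal lattice of $(A\otimes D)\rtimes G$. This invariant classifies all $\Ot$-absorbing actions on separable nuclear $C^*$-algebras (Theorem~\ref{thm:O2}). Together with the equivariant $KK$-theory relative to it, it classifies all $\OI$-absorbing ones (Theorem~\ref{thm:Oinf}). Absorption always refers to the action, and not only to the algebra.

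For the trivial group, these are Kirchberg's theorems \cite{Kir}, for which Gabe gave new proofs in \cite{Gab1,Gab2}. We borrow several tools from that theory:
\begin{itemize}
\item the separation argument of Kirchberg and R{\o}rdam \cite{KR};
\item the use of $C_0(\R)\rtimes\Z$ from \cite{KP};
\item the $2\times2$ matrix and reindexing arguments from \cite{Gab1};
\item the telescoping of homotopies from \cite{LP,Phi}.
\end{itemize}
The corresponding dynamical notions of weak containment, and of $KK$-theory relative to a class of representations, appear in \cite{GS2} and \cite{Sza}. There are two new ingredients. Theorem~\ref{thm:exist} realizes an isomorphism of invariants by equivariant completely positive maps. Its proof uses convex duality in place of Michael selection and abelian subalgebras. Theorem~\ref{thm:extend} shows that, for the circle, the closed subgroups determine the whole invariant.

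Section~2 contains the existence and uniqueness theorems for completely positive maps. In Section~3 we deduce the classification theorems for compact groups. Section~4 treats the circle, and ends with examples showing that neither the finite subgroups nor the full group can be left out.

\subsection{Notation and preliminaries}
Throughout, $G$ is a second countable compact group. A \emph{$G$-algebra} is a $C^*$-algebra $A$ with a continuous action of $G$, and $A^G$ is its fixed point algebra. Homomorphisms and completely positive maps between $G$-algebras are equivariant unless we say otherwise. We identify functionals on $A^G$ with invariant functionals on $A$. Ideals are closed and two-sided, and $\ideal(S)$ is the ideal generated by $S$. The \emph{kernel} of a positive functional is the kernel of its GNS representation. We write $A_\infty=\ell^\infty(A)/c_0(A)$.

Let $\K_G$ denote the compact operators on $\ell^2\otimes L^2(G)$, with the action induced by the regular representation. We call $A$ \emph{$G$-stable} if $A\cong A\otimes\K_G$. The algebras $\K$, $\Ot$ and $\OI$ carry the trivial action, and a $G$-algebra $A$ is \emph{$\Ot$-absorbing} if $A\cong A\otimes\Ot$ equivariantly; similarly for $\OI$. Recall that $(A\otimes\K_G)^G\cong (A\rtimes G)\otimes\K$, and that $A\otimes\K_G\cong B\otimes\K_G$ if and only if the actions on $A\otimes\K$ and $B\otimes\K$ are cocycle conjugate.

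An \emph{$A$--$B$ bimodule} is a countably generated Hilbert $B$-module $\E$ with a compatible action of $G$ and an equivariant homomorphism $A\to\mathcal L(\E)$. We write $\E^\infty$ for the sum of countably many copies of $\E$. The \emph{coefficients} of $\E$ are the maps $a\mapsto\langle\xi,a\xi\rangle$ with $\xi\in\E^G$.

Suppose that $B$ is separable and $G$-stable. Then $\E\oplus B\cong B$ as equivariant Hilbert modules, by the stabilization theorem \cite{MP}. Moreover,
\begin{equation}\label{eq:span}
\E=\overline{\operatorname{span}}\ \E^GB.
\end{equation}
Indeed, every irreducible representation of $G$ is realized on the span of isometries $v_1,\dots,v_n\in M(B)$ with orthogonal ranges. If $\xi_1,\dots,\xi_n\in\E$ transform in the same way, then $\xi=\sum_j\xi_jv_j^*$ is invariant and $\xi_i=\xi v_i$.

\section{The ideal invariant: uniqueness and existence}

In Sections~2 and~3, the $G$-algebras $A$ and $B$ are separable, nuclear and $G$-stable, unless stated otherwise. Their actions are $\alpha$ and $\beta$.

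\begin{df}
For a unital $G$-algebra $D$, let $L_A(D)$ be the lattice of ideals of $(A\otimes D)^G$. For $J\in L_A(D)$ and completely positive maps $r\colon D\to D'$ and $\varphi\colon A\to B$, set
\[r_*J=\ideal((\id\otimes r)(J))\in L_A(D'),\qquad \varphi_*J=\ideal((\varphi\otimes\id)(J))\in L_B(D).\]
An \emph{isomorphism} $\Theta\colon L_A\to L_B$ is a family of order isomorphisms $L_A(D)\to L_B(D)$, one for each separable unital $D$, such that $\Theta r_*=r_*\Theta$ for all $r$.
\end{df}

Tensoring $A$ with $\Ot$ or $\OI$ does not change $L_A$.

\begin{rem}
An isomorphism $\Theta$ extends, with the same properties, to nonseparable $D$. Every $J\in L_A(D)$ is a supremum of ideals $\iota_*J_0$, where $\iota\colon D_0\to D$ is the inclusion of a separable unital invariant subalgebra. We let $\Theta(J)$ be the supremum of the ideals $\iota_*\Theta(J_0)$. This is well defined, because an inclusion of one such ideal in a supremum of others already holds over some separable subalgebra.
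\end{rem}

For an $A$--$B$ bimodule $\E$ and $J\in L_A(D)$, put $X=(\E\otimes D)^G$ and
\[\E_*J=\overline{\operatorname{span}}\,\langle X,JX\rangle\in L_B(D).\]
By \eqref{eq:span} and averaging, $X$ is the closed span of $(\E^G\otimes1)(B\otimes D)^G$. Likewise, if $\F$ is a bimodule with a left action of $B$, then $((\E\otimes_B\F)\otimes D)^G$ is the closed span of $\E^G\otimes(\F\otimes D)^G$. It follows that $\E_*J$ is the supremum of $\varphi_*J$ over the coefficients $\varphi$ of $\E$, and that $(\E\otimes_B\F)_*=\F_*\E_*$. Inequalities such as $\varphi_*\le\E_*$ are meant for all separable $D$ and all $J$.

\begin{nota}
Let $\cP$ be the convex set of completely positive contractions $A\to B$. Let $\overline\cP$ be its point-weak$^*$ closure among the maps $A\to B^{**}$; this is a compact convex set. For an invariant positive functional $\eta$ on $B\otimes D$ and $\varphi\in\overline\cP$, the formula
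\[\eta_\varphi(a\otimes d)=\langle\varphi(a),\eta(\,\cdot\otimes d)\rangle\]
defines an invariant positive functional on $A\otimes D$. It depends affinely and weak$^*$ continuously on $\varphi$.

Let $f\ne0$ be an invariant positive functional on $B$, with GNS triple $(\pi_f,\Hi_f,\xi_f)$. Let $D_f$ be the algebra of those elements of $\pi_f(B)'$ on which $G$ acts norm continuously; it is weakly dense in $\pi_f(B)'$. By nuclearity, $B\otimes D_f$ acts on $\Hi_f$. We write $\omega_f$ for the vector functional of $\xi_f$ on $B\otimes D_f$, and $\omega_{f,\varphi}=(\omega_f)_\varphi$. Finally, $J_f\in L_B(D_f)$ is the kernel of the representation of $(B\otimes D_f)^G$ on $\Hi_f^G=\overline{B^G\xi_f}$.
\end{nota}

A \emph{block} is a tuple $F=(a_1,\dots,a_k)$ of linearly independent self-adjoint elements of $A$ such that $\sum_j\|a_j\|\le1$ and $\alpha_s(a_j)=\sum_iO_{ij}(s)a_i$ for an orthogonal representation $O$ of $G$. By the Peter--Weyl theorem, there is a sequence of blocks whose spans increase and have dense union. A tuple $(c_1,\dots,c_k)$ of self-adjoint elements in a $G$-algebra is \emph{dual to $F$} if it also transforms by $O$, and $\|\sum_jt_jc_j\|\le1$ for all unit vectors $t\in\R^k$. In this case $\sum_ja_j\otimes c_j$ is an invariant contraction.

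\begin{lma}\label{lma:RN}\
\begin{enumerate}
\item Let $\eta$ be an invariant positive functional on $B\otimes D$ such that $\eta(\,\cdot\otimes1)$ is dominated by a multiple of $f$. Then $\eta=\omega_f\circ(\id\otimes r)$ for a completely positive map $r\colon D\to D_f$. Moreover, $\eta$ vanishes on $I\in L_B(D)$ if and only if $r_*I\subseteq J_f$.
\item Let $F$ be a block, and let $g_1,\dots,g_k$ be self-adjoint functionals on $B$ with $\sum_j\|g_j\|\le1$. There is an invariant positive functional $f_0$ with $\|f_0\|\le1$ such that, for every $f\ge f_0$, some tuple $(c_j)$ in $D_f$ dual to $F$ satisfies
\[\sum_jg_j(\varphi(a_j))=\omega_{f,\varphi}\Big(\sum_ja_j\otimes c_j\Big)\qquad\text{for all }\varphi\in\overline\cP.\]
\end{enumerate}
\end{lma}
\begin{proof}
(1) Let $r(d)\in\pi_f(B)'$ be the Radon--Nikodym derivative of $\eta(\,\cdot\otimes d)$. The map $r$ is completely positive, and it is equivariant by uniqueness of the derivative. The last assertion holds because
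\[\langle(\id\otimes r)(y)b\xi_f,b'\xi_f\rangle=\eta(b'^*yb)\qquad\text{for }y\in I\text{ and }b,b'\in B^G.\]

(2) Set $f_0=\sum_j\int_G|g_j|\circ\beta_s^{-1}\,ds$ and $g_i'=\sum_j\int_GO_{ij}(s)\,g_j\circ\beta_s^{-1}\,ds$. Equivariance gives $\sum_jg_j(\varphi(a_j))=\sum_ig_i'(\varphi(a_i))$ for $\varphi\in\cP$, and hence for $\varphi\in\overline\cP$. The $g'_i$ transform by $O$, and $-f\le\sum_it_ig_i'\le f$ for unit vectors $t$. Let $c_i$ be the Radon--Nikodym derivative of $g_i'$.
\end{proof}

The uniqueness result is an equivariant form of the separation argument in \cite{KR}.

\begin{prop}\label{prop:unique}
Let $\E$ be an $A$--$B$ bimodule, and let $\varphi\in\cP$ satisfy $\varphi_*\le\E_*$. Then $\varphi$ is a point-norm limit of coefficients of invariant vectors in the unit ball of $\E^\infty$.
\end{prop}
\begin{proof}
It suffices to approximate $\varphi$ on each block by coefficients of $\E^\infty$. Indeed, the norm condition is then obtained by replacing a vector $\xi$ with $e\xi$, for $e$ in an approximate unit of $A^G$, and using $\|e\xi\|^2\approx\|\varphi(e^2)\|\le1$.

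The coefficients of $\E^\infty$ form a convex cone. If approximation fails, the Hahn--Banach theorem and Lemma~\ref{lma:RN}(2) give $f$, a separable unital $D\subseteq D_f$, and a self-adjoint $y\in(A\otimes D)^G$, such that $\omega_{f,\varphi}(y)<0$ and $\omega_{f,\psi}(y)\ge0$ for all contractive coefficients $\psi$ of $\E$.

The algebra $A\otimes D$ acts on $\E\otimes_B\Hi_f$. By \eqref{eq:span}, the vectors $\xi\otimes\xi_f$ with $\xi\in\E^G$ are dense in the subspace of invariant vectors. So $y$ is positive on this subspace, and $J=\ideal(y_-)$ annihilates it. This implies that $\E_*J$ annihilates $\Hi_f^G$. Hence so does $\varphi_*J$, and $\omega_{f,\varphi}(y_-)=0$. This contradicts $\omega_{f,\varphi}(y)<0$.
\end{proof}

\subsection{Existence of bimodules}
Fix an isomorphism $\Theta\colon L_A\to L_B$. We first find many maps into $B^{**}$ which are compatible with $\Theta$, and then move them into $B$ by successive approximation. Set
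\[J_f'=\Theta^{-1}(J_f),\qquad \cC_f=\{\varphi\in\overline\cP:\omega_{f,\varphi}(J_f')=0\},\qquad\cC=\bigcap_f\cC_f.\]
The sets $\cC_f$ and $\cC$ are compact and convex, and contain $0$.

\begin{lma}\label{lma:C}\
\begin{enumerate}
\item If $\varphi\in\cC$ and $\eta$ vanishes on $\Theta(J)$, then $\eta_\varphi$ vanishes on $J$. In particular, $\varphi_*\le\Theta$ for $\varphi\in\cC\cap\cP$.
\item Let $\ell\colon\overline\cP\to\R$ be continuous, and let $f_0$ be an invariant positive functional with $\|f_0\|\le1$. There is $f\ge f_0$ with $\|f\|\le2$ and $\max_{\cC}\ell=\max_{\cC_f}\ell$.
\end{enumerate}
\end{lma}
\begin{proof}
(1) Choose $f$ and $r$ as in Lemma~\ref{lma:RN}(1). Then $r_*\Theta(J)\subseteq J_f$, so $r_*J\subseteq J_f'$. Thus $\eta_\varphi=\omega_{f,\varphi}\circ(\id\otimes r)$ vanishes on $J$ for every $\varphi\in\cC_f$.

(2) The argument for (1), applied to $\eta=\omega_{f'}$, shows that $\cC_f\subseteq\cC_{f'}$ whenever a multiple of $f$ dominates $f'$. By compactness, $\max_\cC\ell=\inf_n\max_{\cC_{f_n}}\ell$ for some invariant states $f_1,f_2,\dots$. Take $f=f_0+\sum_{n\geq1}2^{-n}f_n$.
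\end{proof}

For a self-adjoint $y\in(A\otimes D)^G$ and a positive contraction $h\in D^G$, define
\[x(y,h)=\big(h(1+y)h-1\big)_+,\]
where $h$ stands for $1\otimes h\in\widetilde A\otimes D$. Since $h^2-1\le0$, this element belongs to $(A\otimes D)^G$.

\begin{lma}\label{lma:dual}
Let $y\in(A\otimes D_f)^G$ be self-adjoint, and let $m>\max_{\varphi\in\cC_f}\omega_{f,\varphi}(y)$. There is a positive $c\in D_f^G$ such that $\langle c\xi_f,\xi_f\rangle<m$ and $x(y,(1+c)^{-1/2})\in J_f'$.
\end{lma}
\begin{proof}
The last condition says that $y\le1\otimes c$ modulo $J_f'$. Consider the sublinear function
\[p(z)=\inf\{\langle c\xi_f,\xi_f\rangle: c\in(D_f^G)_+,\ z\le1\otimes c\text{ modulo }J_f'\}\]
on the self-adjoint part of $(A\otimes D_f)^G$. Choose a linear functional $\omega\le p$ with $\omega(y)=p(y)$. It is positive and vanishes on $J_f'$. Its invariant extension satisfies $\omega(e\otimes d)\le\langle d\xi_f,\xi_f\rangle$ for positive $d\in D_f$ and positive contractions $e\in A^G$. Therefore
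\[\langle\psi(a)d\xi_f,d'\xi_f\rangle=\omega(a\otimes d'^*d),\qquad \psi(a)=0\text{ on }(D_f\xi_f)^\perp,\]
defines an equivariant completely positive contraction $\psi\colon A\to D_f'=\pi_f(B)''$.

By nuclearity of $A$ and Kaplansky's density theorem, $\psi$ is a point-weak limit of maps $\pi_f\circ\psi_n$, where the $\psi_n\colon A\to B$ are completely positive contractions, not necessarily equivariant. A sequence suffices, since $A$ and $\Hi_f$ are separable. By dominated convergence, we may average the $\psi_n$ over $G$. A cluster point $\varphi\in\overline\cP$ then satisfies $\omega_{f,\varphi}=\omega$. So $\varphi\in\cC_f$, and $p(y)=\omega(y)<m$.
\end{proof}

\begin{lma}\label{lma:enough}
Let $D$ be separable, let $J\in L_A(D)$, and let $\eta$ be an invariant state which does not vanish on $\Theta(J)$. Then $\eta_\varphi(J)\ne0$ for some $\varphi\in\cC$.
\end{lma}
\begin{proof}
Suppose not, and let $z\in J$ be strictly positive. By Lemma~\ref{lma:C}(2), there is $f\ge\eta(\,\cdot\otimes1)$ such that $\eta_\varphi(z)=0$ for all $\varphi\in\cC_f$. Write $\eta=\omega_f\circ(\id\otimes r)$, and put $y=(\id\otimes r)(z)$. Lemma~\ref{lma:dual} gives positive contractions $h_n\in D_f^G$ with $x(y,h_n)\in J_f'$ and $h_n\xi_f\to\xi_f$. Since $\xi_f$ is cyclic for $B$, we have $h_n\to1$ strongly.

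Let $\widehat D$ be the $G$-continuous part of the algebra of bounded $*$-strongly convergent sequences in $D_f$. Let $\ev_n,\lambda\colon\widehat D\to D_f$ be the evaluations and the limit map. For $w\in B\otimes\widehat D$, the operators $(\id\otimes\ev_n)(w)$ converge strongly on $\Hi_f$ to $(\id\otimes\lambda)(w)$. Hence, for $I\in L_B(\widehat D)$,
\[(\ev_n)_*I\subseteq J_f\text{ for all }n\quad\Longrightarrow\quad\lambda_*I\subseteq J_f.\]
Applying $\Theta^{-1}$, we get the same implication for $A$ and $J_f'$. Use it for the ideal generated by $x(y,(h_n)_n)$, where $D_f\subseteq\widehat D$ consists of the constant sequences. We obtain $y=x(y,1)\in J_f'$. Since $z$ is strictly positive, $r_*J\subseteq J_f'$. Thus $r_*\Theta(J)\subseteq J_f$, and $\eta$ vanishes on $\Theta(J)$, which is a contradiction.
\end{proof}

The next lemma is the main point: the distance to $\cC$ on a block is controlled by a single element. For a block $F$, let $D_F$ be the universal unital $C^*$-algebra generated by a tuple $(c_j)$ dual to $F$ and an invariant positive contraction $h$. It is a separable $G$-algebra. For $\varphi\in\cP$, put
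\[x_F=x\Big(\sum_ja_j\otimes c_j,\,h\Big),\qquad \Delta_F(\varphi)=\operatorname{dist}\big((\varphi\otimes\id)(x_F),\,\Theta(\ideal(x_F))\big).\]

\begin{lma}\label{lma:perturb}
If $\varphi\in\cP$ and $\Delta_F(\varphi)<\ep$, then there is $\psi\in\cC$ such that $\|\varphi(a_j)-\psi(a_j)\|\le4\ep$ for all $j$.
\end{lma}
\begin{proof}
Let $\ell(\psi)=\sum_jg_j(\psi(a_j))$, with $g_j$ as in Lemma~\ref{lma:RN}(2). By the Hahn--Banach theorem and compactness of $\cC$, it suffices to show that $\ell(\varphi)\le\max_\cC\ell+4\ep$. Choose $f\ge f_0$ as in Lemma~\ref{lma:C}(2). Then $\ell(\psi)=\omega_{f,\psi}(y)$, where $y=\sum_ja_j\otimes c'_j$ for a tuple $(c'_j)$ in $D_f$ dual to $F$.

Let $m>\max_\cC\ell$. Take $c$ from Lemma~\ref{lma:dual}, and put $h'=(1+c)^{-1/2}$. Let $r\colon D_F\to D_f$ be the unital homomorphism with $r(c_j)=c_j'$ and $r(h)=h'$. Then $r_*\ideal(x_F)\subseteq J_f'$, and so $r_*\Theta(\ideal(x_F))\subseteq J_f$. Consequently $(\varphi\otimes\id)(x(y,h'))$ has norm less than $\ep$ on $\Hi_f^G$.

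Now apply the unitization of $\varphi$ to the inequality $h'yh'\le1-h'^2+x(y,h')$. This gives
\[h'(\varphi\otimes\id)(y)h'\le1-h'^2+\ep\qquad\text{on }\Hi_f^G.\]
Evaluating at the vector $h'^{-1}\xi_f$, we get
\[\ell(\varphi)\le\langle c\xi_f,\xi_f\rangle+\ep\big(\|f\|+\langle c\xi_f,\xi_f\rangle\big)\le m+\ep(2+m).\]
Let $m$ decrease to $\max_\cC\ell$, which is at most $1$.
\end{proof}

\begin{thm}\label{thm:exist}
For every isomorphism $\Theta\colon L_A\to L_B$, there is an $A$--$B$ bimodule $\E$ with $\E_*=\Theta$.
\end{thm}
\begin{proof}
We claim that $\cC\cap\cP$ is point-weak$^*$ dense in $\cC$. Let $\psi\in\cC$ be the limit of a net $(\psi_i)$ in $\cP$, and let $F$ be a block. By Lemma~\ref{lma:C}(1), $(\psi_i\otimes\id)(x_F)$ tends weakly to zero modulo $\Theta(\ideal(x_F))$. Passing to convex combinations, we may assume that $\Delta_F(\psi_i)\to0$.

Suppose, in addition, that $\psi$ is within $4\ep$ of some $\varphi\in\cP$ on a finite set. For $a$ in this set, Goldstine's theorem shows that $\psi(a)-\varphi(a)$ is a weak$^*$ limit of elements of $B$ of norm at most $4\ep$. So further convex combinations are also within $5\ep$ of $\varphi$ on this set.

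Choose blocks $F_n$ whose spans increase and have dense union. Choose $\ep_n>0$ so that every linear map bounded by $5\ep_n$ on $F_n$ has norm at most $2^{-n}$ on the span of $F_n$. Given $N$, choose $\varphi_N\in\cP$, as close to $\psi$ as we wish in the point-weak$^*$ topology, with $\Delta_{F_N}(\varphi_N)<\ep_N$. Alternating Lemma~\ref{lma:perturb} with the preceding paragraphs, we find $\varphi'_n\in\cC$ and $\varphi_{n+1}\in\cP$ for $n\ge N$. Both are within $5\ep_n$ of $\varphi_n$ on $F_n$, and $\Delta_{F_{n+1}}(\varphi_{n+1})<\ep_{n+1}$. The two sequences have a common point-norm limit. It lies in $\cC\cap\cP$, and its distance to $\varphi_N$ on the span of $F_N$ is at most $2^{1-N}$. The claim follows.

Let $\E$ be the direct sum of the Kasparov--Stinespring modules of a countable point-norm dense subset of $\cC\cap\cP$. Then $\E_*\ge\varphi_*$ for all $\varphi\in\cC\cap\cP$. By the claim and Lemma~\ref{lma:enough}, a state which vanishes on $\E_*J$ also vanishes on $\Theta(J)$. So $\E_*\ge\Theta$.

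For the converse, let $\varphi\in\cC\cap\cP$. In its Kasparov--Stinespring module, every invariant vector is a limit of vectors $\sum_{i=1}^na_i\otimes b_i$, where $(a_i)$ and $(b_i)$ transform by conjugate unitary representations. For the corresponding action on $M_{n+1}$ which fixes $e_{00}$, the elements $a=\sum_ia_i\otimes e_{0i}$ and $b=\sum_ib_i\otimes e_{i0}$ are invariant. The coefficient $\chi$ of such a vector satisfies
\[(\chi\otimes\id)(x)\otimes e_{00}=b^*\,(\varphi\otimes\id)\big(a^*(x\otimes e_{00})a\big)\,b.\]
Let $\iota\colon D\to D\otimes M_{n+1}$ be the embedding at $e_{00}$. For $x\in J$, the right-hand side lies in $\Theta(\iota_*J)=\iota_*\Theta(J)$, whose $e_{00}$-corner is $\Theta(J)$. Hence $\chi_*\le\Theta$, and so $\E_*\le\Theta$.
\end{proof}

\section{Classification of compact group actions}

Put $\M=(M(B)^G)_\infty$, which acts by multipliers on $B_\infty$. Let $C$ be a separable $C^*$-algebra. For completely positive contractions $\Phi,\Psi\colon C\to B_\infty$, write $\Phi\succeq\Psi$ if $\Psi=c^*\Phi(\cdot)c$ for a contraction $c\in\M$. By a diagonal argument, it is enough to have this approximately on finite sets. Approximate unitary equivalence, denoted $\approx$, is always implemented by invariant unitary multipliers.

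\begin{lma}\label{lma:dom}
Let $B$ be $\OI$-absorbing. If $\varphi\colon A\to B$ is a homomorphism and $\psi\in\cP$ satisfies $\psi_*\le\varphi_*$, then $\varphi\succeq\psi$.
\end{lma}
\begin{proof}
By Proposition~\ref{prop:unique}, $\psi$ is a limit of maps $\sum_ib_i^*\varphi(\cdot)b_i$, with $b_i\in B^G$ and $\sum_ib_i^*b_i\le1$. Take $c=\sum_is_ib_i$, where the $s_i\in\M\cap B'$ are isometries with orthogonal ranges.
\end{proof}

For homomorphisms $\Phi,\Psi\colon C\to B_\infty$, let $Q(\Phi,\Psi)$ be the commutant of $\operatorname{diag}(\Phi,\Psi)(C)$ in $M_2(\M)$, modulo its annihilator. Let $p$ and $q$ be the images of $e_{11}$ and $e_{22}$. The next lemma is the $2\times 2$ matrix argument of \cite{Gab1}.

\begin{lma}\label{lma:2x2}
Let $B$ be $\OI$-absorbing.
\begin{enumerate}
\item If $\Phi\succeq\Psi$, then $q$ is equivalent to a subprojection of $p$.
\item If $p$ and $q$ are full and have the same class in $K_0(Q(\Phi,\Psi))$, then $\Phi$ and $\Psi$ are conjugate by a unitary in $\M$.
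\item If $B$ is $\Ot$-absorbing and $\Phi\succeq\Psi\succeq\Phi$, then $\Phi$ and $\Psi$ are conjugate by a unitary in $\M$.
\end{enumerate}
\end{lma}
\begin{proof}
(1) If $\Psi=c^*\Phi(\cdot)c$, then $|\Phi(x)c-c\Psi(x)|^2=\Psi(x)^*(c^*c-1)\Psi(x)\le0$. So $c\otimes e_{12}$ gives the required partial isometry.

(2) The algebra $\M$ contains a unital copy of $\OI$ commuting with the ranges of $\Phi$ and $\Psi$. Hence $p$ and $q$ are properly infinite. Full properly infinite projections with the same $K_0$-class are equivalent \cite{Cun}. Lifting a partial isometry, we get a contraction $v\in\M$ with $\Phi v=v\Psi$, $v^*v\Psi=\Psi$ and $vv^*\Phi=\Phi$. The Halmos unitary dilation of $v$ conjugates $\operatorname{diag}(\Phi,0)$ to $\operatorname{diag}(\Psi,0)$. By stability, there are isometries $s_1,s_2\in\M$ with $s_1s_1^*+s_2s_2^*=1$ such that $s_1$ acts as a unit on both ranges. The resulting isomorphism $M_2(\M)\cong\M$ gives the desired unitary.

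(3) By (1), both projections are full. They commute with a unital copy of $\Ot$, so their $K_0$-classes vanish.
\end{proof}

\begin{thm}\label{thm:O2}
Let $A$ and $B$ be separable, nuclear, $G$-stable and $\Ot$-absorbing. Then every isomorphism $\Theta\colon L_A\to L_B$ is induced by an equivariant isomorphism $A\to B$, which is unique up to approximate unitary equivalence.
\end{thm}
\begin{proof}
Uniqueness follows from Lemmas~\ref{lma:dom} and~\ref{lma:2x2}. By Theorem~\ref{thm:exist}, there are nondegenerate bimodules $\E\cong\E^\infty$ and $\F\cong\F^\infty$ with $\E_*=\Theta$ and $\F_*=\Theta^{-1}$. Let $\mathfrak c$ and $\mathfrak d$ be the point-norm closures of the sets of coefficients of invariant vectors in their unit balls.

\emph{Step 1: $\id_A$ is a limit of compositions $\chi\circ\psi$ with $\psi\in\mathfrak c$ and $\chi\in\mathfrak d$.}
By Proposition~\ref{prop:unique}, it is a limit of coefficients of invariant vectors $\zeta\in\E\otimes_B\F$ with $\|\zeta\|<1$. We may take $\zeta=\sum_{i=1}^n\xi_i\otimes\eta_i$ with $\xi_i$ and $\eta_i$ invariant. Using isometries $s_i\in M(B)^G$ with orthogonal ranges, we write $\zeta=\xi\otimes\eta$, where $\xi=\sum_i\xi_is_i^*$ and $\eta=\sum_is_i\eta_i$. For small $\delta>0$, both factors in $\zeta=\xi(|\xi|+\delta)^{-1}\otimes(|\xi|+\delta)\eta$ have norm at most one. This proves Step~1.

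\emph{Step 2: given a finite set $S\subseteq A$ and $\ep>0$, there is $\psi_0\in\mathfrak c$ such that every $\psi\in\mathfrak c$ is within $\ep$ on $S$ of $c^*\psi_0(\cdot)c$, for some contraction $c\in M(B)^G$.}
Choose $\psi_0\in\mathfrak c$ and $\chi_0\in\mathfrak d$ with $\chi_0\circ\psi_0$ close to the identity on $S$. Then $\psi$ is close to $(\psi\circ\chi_0)\circ\psi_0$ on $S$, and $\id_B\succeq\psi\circ\chi_0$ by Lemma~\ref{lma:dom}.

\emph{Step 3: there is a homomorphism $\pi\colon A\to B_\infty$, represented by a sequence in $\mathfrak c$, such that $\pi\succeq\psi$ for all $\psi\in\mathfrak c$.}
By stabilization, $\E$ gives a homomorphism $\theta\colon A\to M(B)$ such that $\mathfrak c$ is the closure of the maps $b^*\theta(\cdot)b$, for contractions $b\in B^G$. Choose isometries $s_j\in M(B)^G$ with $\sum_js_js_j^*=1$ strictly, and put $\theta^\infty=\sum_js_j\theta(\cdot)s_j^*$. The compressions of $\theta^\infty$ also belong to $\mathfrak c$. Let $(t_j)$ be dense in $(0,1)$, and let $(e_n)$ be an approximate unit in $B^G$ which is quasicentral for $\theta(A)$. Set $k_n=\sum_{j\le n}t_js_je_ns_j^*$, and define a homomorphism
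\[\Phi\colon C_0(0,1)\otimes A\to B_\infty,\qquad\Phi(f\otimes a)=(f(k_n)\theta^\infty(a))_n.\]
It satisfies
\begin{equation}\label{eq:point}
\Phi(f\otimes a)s_jb=f(t_j)s_j\theta(a)b\qquad\text{for }b\in B.
\end{equation}
If $0\le f\le1$, then $\Phi(f\otimes\cdot\,)$ is represented by a sequence in $\mathfrak c$.

We claim that $\Phi\succeq\Phi\circ(\tau\otimes\id)$ for every automorphism $\tau$ of $C_0(0,1)$. Fix finitely many contractions $f$ and $a$, and $\ep>0$. Choose a positive contraction $e\in A^G$ with $\|eae-a\|<\ep$. Choose positive functions $g_1,\dots,g_m$ with sum at most $1$, and distinct indices $j_1,\dots,j_m$, such that $\|\tau(f)-\sum_lf(t_{j_l})g_l\|<\ep$. By Step~2, there are $\psi_0=b^*\theta(\cdot)b$ and contractions $c_l\in\M$ such that $c_l^*\psi_0(\cdot)c_l$ is within $\ep/m$ of $\Phi(g_l\otimes\cdot\,)$ on $e^2$ and on the elements $eae$. Put $c=\sum_ls_{j_l}\theta(e)bc_l$. Then $c^*c=\sum_lc_l^*\psi_0(e^2)c_l\le1+\ep$. By \eqref{eq:point},
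\[c^*\Phi(f\otimes a)c=\sum_lf(t_{j_l})c_l^*\psi_0(eae)c_l,\]
and this is within $3\ep$ of $\Phi(\tau(f)\otimes a)$. The claim is proved.

Identify $(0,1)$ with $\R$, and let $\tau$ be translation by $1$. The claim for $\tau$ and $\tau^{-1}$, together with Lemma~\ref{lma:2x2}(3), gives a unitary in $\M$ implementing $\tau\otimes\id$. So $\Phi$ extends to $(C_0(\R)\rtimes\Z)\otimes A$.

Choose $0\le g\in C_c(\R)$ with $\sum_k\tau^k(g)^2=1$ and $g=1$ on some open interval $U$. With $u$ the canonical unitary, $P=\sum_kgu^kg$ is a projection in $C_0(\R)\rtimes\Z$. Set $\pi(a)=\Phi(P\otimes a)$. Compressing by $\Phi(P\otimes e)\in\M$, for $e$ in an approximate unit of $A^G$, shows that $\Phi(f\otimes\cdot\,)\succeq\pi$ if $0\le f\le1$ and $fg=g$. Thus $\pi$ is represented by a sequence in $\mathfrak c$. On the other hand, take $0\le f\le1$ supported in $U$, with $f(t_j)=1$ for some $j$. Then $fPf=f^2$, so $\pi\succeq\Phi(f^2\otimes\cdot\,)$. By \eqref{eq:point}, $\pi\succeq\psi$ for all $\psi\in\mathfrak c$.

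\emph{Step 4: intertwining.}
Let $(\pi_n)$ be a sequence in $\mathfrak c$ representing $\pi$. Each subsequence defines a homomorphism $A\to B_\infty$ which dominates every $\psi\in\mathfrak c$. By Step~2, it dominates every sequence in $\mathfrak c$. By Lemma~\ref{lma:2x2}(3), any two subsequences are therefore unitarily equivalent. Hence, on a given finite set, $\pi_m$ and $\pi_n$ are arbitrarily close up to invariant unitaries once $m$ and $n$ are large. So unitary conjugates of a subsequence converge pointwise to a homomorphism $\varphi\in\mathfrak c$, and $\varphi\succeq\psi$ for all $\psi\in\mathfrak c$. In particular, $\varphi_*=\Theta$.

By symmetry, there is a homomorphism $\varphi'\colon B\to A$ with $\varphi'_*=\Theta^{-1}$. Lemmas~\ref{lma:dom} and~\ref{lma:2x2} give $\varphi'\circ\varphi\approx\id_A$ and $\varphi\circ\varphi'\approx\id_B$. Elliott's intertwining argument \cite[Section~2.3]{Ror} yields an isomorphism which is a limit of conjugates of $\varphi$ by invariant unitaries. It is equivariant and induces $\Theta$.
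\end{proof}

For an arbitrary $G$-algebra $A$, we write $L_A$ for $L_{A\otimes\K_G}$. Thus $L_A(D)$ is the ideal lattice of $(A\otimes D)\rtimes G$. If $A$ is unital, let $I_A\in L_A(\C)$ be the ideal of $A\rtimes G$ generated by the projection of $C^*(G)$ onto the trivial representation.

\begin{cor}\label{cor:O2}
Let $\alpha$ and $\beta$ be arbitrary actions of $G$ on separable nuclear $C^*$-algebras $A$ and $B$.
\begin{enumerate}
\item The actions $\alpha\otimes\id_{\Ot\otimes\K}$ and $\beta\otimes\id_{\Ot\otimes\K}$ are cocycle conjugate if and only if $L_A\cong L_B$.
\item If $A$ and $B$ are unital, then $\alpha\otimes\id_{\Ot}$ and $\beta\otimes\id_{\Ot}$ are conjugate if and only if some isomorphism $L_A\to L_B$ sends $I_A$ to $I_B$.
\end{enumerate}
\end{cor}
\begin{proof}
Necessity is clear, and (1) is Theorem~\ref{thm:O2}. For (2), let $e\in\K_G$ be the projection onto an invariant unit vector. The ideal $I_A$ corresponds to the ideal generated by $1\otimes e$. Theorem~\ref{thm:O2} gives an isomorphism $\varphi\colon A\otimes\Ot\otimes\K_G\to B\otimes\Ot\otimes\K_G$ such that $\varphi(1\otimes e)$ and $1\otimes e$ generate the same ideal of the fixed point algebra. This algebra absorbs $\Ot$, so the two projections are equivalent in it. The corresponding corners are equivariantly isomorphic.
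\end{proof}

\subsection{Actions absorbing $\OI$}
In this subsection, $A$ and $B$ are also $\OI$-absorbing, and $\Theta\colon L_A\to L_B$ is an isomorphism.

\begin{df}
A \emph{$\Theta$-cycle} consists of a Hilbert $B$-module $\E$ and two homomorphisms $\sigma_\pm\colon A\to\mathcal L(\E)$ with pointwise compact difference, each of which makes $\E$ into a bimodule with $\E_*\le\Theta$. A \emph{homotopy} is a pair of this kind over $C([0,1],B)$ all of whose fibers are $\Theta$-cycles. We write $KK^G(\Theta;A,B)$ for the group of homotopy classes.
\end{df}

Without the condition $\E_*\le\Theta$, this is the Cuntz picture of $KK^G(A,B)$; compare the groups in \cite{Sza}. A \emph{$\Theta$-homomorphism} is a homomorphism $\varphi\colon A\to B$ with $\varphi_*\le\Theta$. It defines the cycle $(B,\varphi,0)$.

By Theorem~\ref{thm:O2}, there is a homomorphism
\[\theta\colon A\to A\otimes\Ot\cong B\otimes\Ot\to B\otimes\OI\cong B\]
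with $\theta_*=\Theta$. By stability, we may assume that $\theta(A)s_0=0$ for an isometry $s_0\in M(B)^G$. Let $\theta^\infty=\theta\otimes1$ act on $B^\infty=\ell^2(B)$. The next proof follows Arveson \cite{Arv}.

\begin{lma}\label{lma:absorb}
Let $\E$ be a bimodule with left action $\sigma$ and $\E_*\le\Theta$. There is an invariant unitary $W\colon\E\oplus B^\infty\to B^\infty$ such that $W(\sigma\oplus\theta^\infty)W^*-\theta^\infty$ is pointwise compact. The same holds over $C([0,1],B)$ if all fibers of $\E$ satisfy the hypothesis.
\end{lma}
\begin{proof}
Embed $\E^\infty$ as a direct summand of $B$, and let $\rho\colon\widetilde A\to M(B)$ be the unital extension of the left action. A quasicentral approximate unit gives positive elements $f_n\in B^G$ with $\sum_nf_n^2=1$ strictly and $\rho(a)-\sum_nf_n\rho(a)f_n\in B$ for all $a$.

There are invariant vectors $c_n\in B^\infty$ such that $\langle c_n,\theta^\infty(a)c_n\rangle$ is within $2^{-n-1}$ of $f_n\rho(a)f_n$, for $a=1$ and for the first $n$ terms of a dense sequence in $A$. Indeed, Proposition~\ref{prop:unique} gives vectors $c$ doing this on finite subsets of $A$. To include $a=1$, replace $c$ by $\theta^\infty(e)c\oplus s_0(1-\rho(e^2))^{1/2}f_n$, with $e$ in an approximate unit of $A^G$.

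The column $(c_n)_n$ is an operator $B\to(B^\infty)^\infty\cong B^\infty$. Its polar part is an invariant isometry which compresses $\theta^\infty$ to $\rho$ modulo compacts, and hence intertwines them modulo compacts. So $\sigma^\infty$ is a direct summand of $\theta^\infty$ modulo compacts, and $W$ comes from the shift $\E\oplus\E^\infty\cong\E^\infty$. Over $C([0,1],B)$, the hypothesis of Proposition~\ref{prop:unique} can be checked fiberwise, and the proof is the same.
\end{proof}

\begin{thm}\label{thm:KK}
Every element of $KK^G(\Theta;A,B)$ is represented by a homomorphism $\varphi\colon A\to B$ with $\varphi_*=\Theta$. Any two such representatives are approximately unitarily equivalent.
\end{thm}
\begin{proof}
Consider $\Theta$-homomorphisms modulo homotopy through $\Theta$-homomorphisms. They form a semigroup under Cuntz sum. Let $\Gamma$ be its Grothendieck group. Choose an isomorphism $j\colon B\otimes\OI\to B$ such that $j(\,\cdot\otimes1)$ is approximately unitarily equivalent to $\id_B$, and is homotopic to it through maps inducing the identity on $L_B$. This is possible because unital endomorphisms of $\OI$ are asymptotically inner \cite{Phi}.

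Let $p_0,p_-\in\OI$ be nonzero projections with $K_0$-classes $0$ and $-[1]$. Put $\bar\psi=j(\psi(\cdot)\otimes p_-)$. Up to homotopy and up to $\approx$, the map $\psi\oplus\bar\psi$ equals $j(\psi(\cdot)\otimes p_0)$, which is homotopic to its double. So $[\bar\psi]=-[\psi]$ in $\Gamma$. Every element $[\varphi]-[\psi]$ is thus represented by $\varphi\oplus\bar\psi\oplus\theta\oplus\bar\theta$, which induces $\Theta$.

If $\varphi_*=\Theta$ and $\psi_*\le\Theta$, then
\begin{equation}\label{eq:absorb}
\varphi\oplus\psi\oplus\bar\psi\approx\varphi.
\end{equation}
To see this, work in $Q(\varphi,\varphi\oplus j(\psi\otimes p_0))$. There $q=q_1+q_2$, where $q_1$ is equivalent to $p$. The projection $q_2$ is subequivalent to $p$ by Lemma~\ref{lma:dom}. Its class is zero because $p_0\OI p_0$ contains $\Ot$ unitally. Now Lemma~\ref{lma:2x2}(2) applies.

Let $(\varphi_t)$ be a homotopy of $\Theta$-homomorphisms whose endpoints induce $\Theta$, and take a fine partition $0=t_0<\dots<t_n=1$. On a given finite set, the maps
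\[\varphi_0\oplus\bigoplus_{i=1}^n(\bar\varphi_{t_i}\oplus\varphi_{t_i})\qquad\text{and}\qquad\bigoplus_{i=0}^{n-1}(\varphi_{t_i}\oplus\bar\varphi_{t_i})\oplus\varphi_1\]
are close. So $\varphi_0\approx\varphi_1$ by \eqref{eq:absorb}. If $\varphi$ and $\psi$ induce $\Theta$ and agree in $\Gamma$, then $\varphi\oplus\chi\oplus\bar\chi$ and $\psi\oplus\chi\oplus\bar\chi$ are homotopic for some $\chi$. Hence $\varphi\approx\psi$.

It remains to show that the natural map $\Gamma\to KK^G(\Theta;A,B)$ is bijective. Embed $\widetilde\K$ unitally in $\OI$ by $e_{ik}\mapsto s_is_k^*$. Given a cycle $(\E,\sigma_\pm)$, choose $W$ for $\sigma_-$ as in Lemma~\ref{lma:absorb}. The maps $\rho_\pm=W(\sigma_\pm\oplus\theta^\infty)W^*$ take values in $B\otimes\widetilde\K\subseteq B\otimes\OI$, and $j\rho_\pm$ are $\Theta$-homomorphisms. Put
\[\Lambda(\E,\sigma_\pm)=[j\rho_+]-[j\rho_-]\in\Gamma.\]
Another choice $VW$ gives maps $\rho'_\pm=V\rho_\pm V^*$, where $V$ commutes with $\theta^\infty$ modulo compacts. Rotating $\operatorname{diag}(V,1)$ to $\operatorname{diag}(1,V)$ gives a homotopy from $\rho'_+\oplus\rho_-$ to $\rho_+\oplus\rho'_-$ in $M_2(B\otimes\widetilde\K)$. So $\Lambda$ does not depend on $W$. The same construction over $C([0,1],B)$ shows that $\Lambda$ is homotopy invariant.

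For a cycle $(B,\varphi,\psi)$ given by $\Theta$-homomorphisms, we may take $W$ to be the shift. This gives $\Lambda(B,\varphi,\psi)=[\varphi]-[\psi]$, and injectivity follows.

For surjectivity, let $X\subseteq B$ be the closed right ideal generated by $j(B\otimes\K)$. The module $\{f\in C([0,1],B):f(0)\in X\}$ is a homotopy between $(B,j\rho_\pm)$ and $(X,j\rho_\pm)$. The latter cycle is the image of $(B^\infty,\rho_\pm)$ under $j(\,\cdot\otimes1)$, so it is homotopic to $(B^\infty,\rho_\pm)$. This cycle differs from $(\E,\sigma_\pm)$ by a degenerate one.
\end{proof}

By the identification with $\Gamma$, composition of homomorphisms extends uniquely to a biadditive product on the groups $KK^G(\Theta;\cdot,\cdot)$. It lifts the Kasparov product on $KK^G$, and invertibility below refers to it.

\begin{thm}\label{thm:Oinf}
Let $A$ and $B$ be separable, nuclear, $G$-stable and $\OI$-absorbing. Then $A$ and $B$ are equivariantly isomorphic if and only if there are an isomorphism $\Theta\colon L_A\to L_B$ and an element of $KK^G(\Theta;A,B)$ with an inverse in $KK^G(\Theta^{-1};B,A)$.
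\end{thm}
\begin{proof}
Necessity is clear. Conversely, represent the two classes by homomorphisms inducing $\Theta$ and $\Theta^{-1}$. By Theorem~\ref{thm:KK}, both compositions are approximately unitarily equivalent to the identity. Elliott's intertwining argument finishes the proof.
\end{proof}

\section{Restrictions to closed subgroups of the circle}

We now take $G=\T$. For a $\T$-algebra $(D,\delta)$, we write $D_k=\{d:\delta_t(d)=t^kd\text{ for all }t\}$. For a closed subgroup $H$, we write $E_H$ for averaging over $H$, and $H^\perp\subseteq\Z$ for the annihilator. Until Theorem~\ref{thm:circle}, $A$ and $B$ are separable, nuclear and $\T$-stable. In particular, there is a unitary $u\in M(A)$ with $\alpha_t(u)=tu$, and similarly for $B$.

\begin{df}
The \emph{subgroup invariant} of $A$ consists of:
\begin{enumerate}
\item the ideal lattices of the algebras $A^H$, for closed $H\subseteq\T$;
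\item the actions of $\T\times\Z$ on these lattices given by $\alpha$ and $\Ad u$;
\item the maps $I\mapsto I\cap A^K$ from ideals of $A^H$ to ideals of $A^K$, for $H\subseteq K$.
\end{enumerate}
\end{df}

This does not depend on $u$. If $A=A_0\otimes\K_\T$, then $A^H$ is the stabilization of $(A_0\otimes C(\T/H))\rtimes\T$, which is Morita equivalent to $A_0\rtimes H$ by Green's imprimitivity theorem \cite{Wil}. Under this equivalence, (2) becomes the action from the Introduction, up to fixed sign conventions, and (3) becomes induction of ideals.

An isomorphism of subgroup invariants also commutes with the maps $I\mapsto\ideal(E_H(I))$, from ideals of $A^K$ to ideals of $A^H$, for arbitrary $H$ and $K$. Indeed, let $I'$ be the smallest ideal of $A^{H\cap K}$ containing $I$. Since $(H\cap K)^\perp=H^\perp+K^\perp$, the algebra $A^{H\cap K}$ is the closed span of the sets $A^Ku^k$ with $k\in H^\perp$. This gives
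\begin{equation}\label{eq:mackey}
\ideal(E_H(I))=\ideal(E_H(I'))=A^H\cap\bigvee_{h\in H}\alpha_h(I').
\end{equation}

Our plan is to describe an ideal of $(A\otimes D)^\T$ by slicing it with states on $D$, and to transport the slices from $A$ to $B$. The first two lemmas supply the states that we need.

\begin{lma}\label{lma:over}
Let $\gamma$ be a circle action on a separable $C^*$-algebra $C$, and let $P\in\Prim(C)$. There is $P_0\in\Prim(C^\T)$ such that every pure state of $C^\T$ with kernel $P_0$ extends to a pure state of $C$ with kernel $P$.
\end{lma}
\begin{proof}
Passing to a quotient, we may assume that $\bigcap_t\gamma_t(P)=0$. Then every nonzero invariant ideal $I$ is essential, and so $I^\T$ is essential in $C^\T$. By separability, there are nonzero invariant ideals $I_n$ such that every nonzero invariant ideal contains one of them. Since $\Prim(C^\T)$ is a Baire space, it has a point $P_0$ containing no $I_n^\T$.

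Take a pure state with kernel $P_0$, and a pure extension $\omega$ with kernel $P'$. Then $P'$ contains no $I_n$, so $\bigcap_t\gamma_t(P')=0\subseteq P$. Since $P$ is prime, repeated bisection gives closed arcs $S_n$ shrinking to a point $t$, with $\bigcap_{s\in S_n}\gamma_s(P')\subseteq P$. For $x\in\gamma_t(P')$, we get
\[\|x+P\|\le\sup_{s\in S_n}\|x+\gamma_s(P')\|\to0.\]
Hence $\gamma_t(P')\subseteq P$. By symmetry, $\gamma_s(P)\subseteq P'$ for some $s$. The set $\{r\in\T:\gamma_r(P)\subseteq P\}$ is a closed subsemigroup of $\T$, and hence a subgroup. So $\gamma_{ts}(P)=P$, and therefore $\gamma_t(P')=P$. The state $\omega\circ\gamma_t^{-1}$ is the required extension.
\end{proof}

Call a pure state of a separable $\T$-algebra $D$ \emph{special} if its restriction to $D^\T$ is also pure. Applying Lemma~\ref{lma:over} to $D^H$, and extending once more, we see that every primitive ideal of $D^H$ is the kernel of the restriction of a special state of $D$.

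We will use the following form of excision \cite{AAP}. For each pure state $\rho$ of a separable $C^*$-algebra, there is a positive contraction $c$ such that $\rho$ is the only state with value $1$ at $c$. We say that $c$ \emph{peaks} at $\rho$. Any sequence of states whose values at $c$ tend to $1$ then converges to $\rho$.

\begin{lma}\label{lma:special}
Let $\rho$ be a special state of a separable $\T$-algebra $D$, with stabilizer $K\subseteq\T$. Let $e\in D^\T$ peak at $\rho_0=\rho|_{D^\T}$, and let $q=\lim_me^m\in D^{**}$.
\begin{enumerate}
\item The closure of $qDq$ is a $C^*$-algebra equivariantly isomorphic to $C(\T/K)$, and $\rho$ is given by a character of it. Moreover, $\rho(D_k)\ne0$ if and only if $k\in K^\perp$.
\item Distinct translates of $\rho$ are inequivalent pure states.
\item There are positive elements $c_m\in D$ with $\rho(c_m)>0$ and with the following property. Let $H_m$ and $H$ be closed subgroups such that either $H_m=H$ for all $m$, or $H=\T$ and $|H_m|\to\infty$. Let $g_m$ be $H_m$-invariant states with $g_m(c_m)>0$. Then there are $H_m$-invariant unit vectors in the GNS spaces of the $g_m$ whose vector states converge to $\rho\circ E_H$.
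\end{enumerate}
\end{lma}
\begin{proof}
(1) We have $qD^\T q=\C q$. For $d\in D_k$ and $d'\in D_l$, the product $(qdq)(qd'q)$ is the weak$^*$ limit of $qde^md'q\in qD_{k+l}q$. Taking $l=-k$, we see that $qD_kq$ is either zero or spanned by a unitary. Hence the $k$ for which it is nonzero form a subgroup $\Lambda\subseteq\Z$, and the closure $Q$ of $qDq$ is $C^*(\Lambda)$. The extensions of $\rho_0$ are the states supported on $q$. They form a face, which is identified with the state space of $Q$. So the pure extensions correspond to characters, and $\Lambda=K^\perp$.

(2) By (1), $q$ has rank one in the GNS representation of $\rho$. So only one vector state of this representation extends $\rho_0$.

(3) By averaging, we find $c\in D^K$ peaking at $\rho$. Put
\[z_m=(c-1+\tfrac1m)_+\,(e-1+\tfrac1m)_+\in D^K,\qquad c_m=z_m^*z_m.\]
Then $\rho(c_m)=m^{-4}$. Let $\xi_m$ be the cyclic vector of $g_m$, so that $z_m\xi_m\ne0$.

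If $H=\T$, use the normalized vectors $(e-1+\frac1m)_+\xi_m$. Their states converge to $\rho_0$ on $D^\T$, and eventually vanish on each $D_k$ with $k\ne0$.

If $H$ is finite, let $\eta_m$ be the normalization of $z_m\xi_m$. It is $(H\cap K)$-invariant, and its vector state converges to $\rho$. Consider the translates $h\eta_m$, for $h\in H/(H\cap K)$. Any cluster point of the maps $d\mapsto(\langle d\,h'\eta_m,h\eta_m\rangle)_{h,h'}$ on $\widetilde D$ is completely positive. Its diagonal entries are pairwise inequivalent pure states by (2), so its other entries vanish. Therefore the states of the normalized vectors $\sum_hh\eta_m$ converge to $\rho\circ E_H$.
\end{proof}

From now on, $D$ is separable and unital. For $J\in L_A(D)$ and a positive functional $\rho$ on $D$, define the \emph{slice}
\[J(H,\rho)=\ideal\big(E_H((\id\otimes\rho)(J))\big)\subseteq A^H.\]
On $(A\otimes D)^\T$ we have $E_H\circ(\id\otimes\rho)=\id\otimes(\rho\circ E_H)$, so the slice depends only on $\rho|_{D^H}$. Also,
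\begin{equation}\label{eq:translate}
J(H,\rho\circ\delta_t)=\alpha_t^{-1}(J(H,\rho)).
\end{equation}

\begin{lma}\label{lma:slice}
Let $J\in L_A(D)$.
\begin{enumerate}
\item If $r\colon D\to D'$ is completely positive and $\rho$ is a positive functional on $D'$, then
\[(r_*J)(H,\rho)=\bigvee_{k\in\Z,\ d\in D'_k}u^k\,J\big(H,\rho(d^*r(\cdot)d)\big)\,u^{-k}.\]
\item If $\rho|_{D^H}$ vanishes on the intersection of the kernels of positive functionals $\rho_i|_{D^H}$, then $J(H,\rho)\subseteq\bigvee_iJ(H,\rho_i)$.
\item If $\rho$ is special with stabilizer $K$, then $(\id\otimes\rho)(J)$ is dense in $J(K,\rho)$. In particular, $J(H,\rho)=\ideal(E_H(J(K,\rho)))$ for all $H$.
\item If every slice of $J$ is contained in the corresponding slice of $J_1\in L_A(D)$, then $J\subseteq J_1$.
\end{enumerate}
\end{lma}
\begin{proof}
(1) The algebra $(A\otimes D')^\T$ is the closed span of the elements $y=au^{-k}\otimes d$, with $a\in A^\T$ and $d\in D'_k$. For $z\ge0$ we have $(\sum_{i=1}^ny_i)^*z(\sum_{i=1}^ny_i)\le n\sum_iy_i^*zy_i$. So the left-hand side is generated by the slices of $y^*(\id\otimes r)(x)y$, for such $y$ and for $x\in J_+$. These slices are the elements
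\[u^kE_H\big((\id\otimes\rho(d^*r(\cdot)d))(a^*xa)\big)u^{-k}.\]

(2) On $D^H$, the functional $\rho$ is a bounded weak$^*$ limit of sums of functionals $\rho_i(d^*\cdot d)$, with $d\in\sum_{k\in H^\perp}D_k$. Use the same inequality, part (1) with $r=\id$, and the fact that $u^k\in M(A^H)$ for $k\in H^\perp$.

(3) Put $R=\id\otimes\rho$ on $(A\otimes D)^\T$. By Lemma~\ref{lma:special}(1), $R$ has dense range in $A^K$, and $R(x(1\otimes e^m)y)\to R(x)R(y)$ in norm. So the closure of $R(J)$ is an ideal.

(4) Let $P\supseteq J_1$ be a primitive ideal of $C=(A\otimes D)^\T$. The action $\alpha\otimes\id$ on $C$ has fixed point algebra $A^\T\otimes D^\T$. Since $A^\T$ is nuclear, every primitive ideal of this tensor product is the kernel of a product of pure states \cite{Bla}. By Lemma~\ref{lma:over}, $P$ is the kernel of a state $\omega$ whose restriction to $A^\T\otimes D^\T$ is such a product, say with second factor $\rho_0$.

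Let $\rho$ be a pure extension of $\rho_0$ to $D$, and use the notation of Lemma~\ref{lma:special}. The invariant extension of $\omega$ to $A\otimes D$ is supported on $1\otimes q$, so it factors through $A\otimes C(\T/K)$. Since $(A\otimes C(\T/K))^\T\cong A^K$, we have $\omega=\omega'\circ(\id\otimes\rho)$ on $C$, for a state $\omega'$ of $A^K$. By (3), $\omega'$ vanishes on $J_1(K,\rho)$, and hence on $J(K,\rho)$. Thus $\omega(J)=0$, and $J\subseteq P$.
\end{proof}

\begin{thm}\label{thm:extend}
Let $(\Theta_H)$ be an isomorphism between the subgroup invariants of $A$ and $B$. There is a unique isomorphism $\Theta\colon L_A\to L_B$ such that
\begin{equation}\label{eq:transport}
\Theta(J)(H,\rho)=\Theta_H(J(H,\rho))\qquad\text{for all }J,\ H\text{ and }\rho.
\end{equation}
\end{thm}
\begin{proof}
Fix $J\in L_A(D)$, and write $I(H,\rho)=\Theta_H(J(H,\rho))$. Consider the positive elements $y\in(B\otimes D)^\T$ such that $E_H((\id\otimes\rho)(y))\in I(H,\rho)$ for all $H$ and $\rho$. They form a closed hereditary cone. By Lemma~\ref{lma:slice}(1) for $J$, and the computation in its proof, this cone is invariant under $y\mapsto z^*yz$ for $z\in(B\otimes D)^\T$. So it is the positive part of an ideal $J'$, and $J'(H,\rho)\subseteq I(H,\rho)$.

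\textbf{Claim.} \emph{If $\rho$ is special with stabilizer $K$, then $J'(K,\rho)=I(K,\rho)$.}

Suppose not. Then some special state $\omega$ of $B$ vanishes on $J'(K,\rho)$, but not on $I(K,\rho)$. Let $(b_m)$ and $(c_m)$ be the sequences of Lemma~\ref{lma:special}(3) for $\omega$ and $\rho$, and set
\[y_m=\int_\T\beta_t(b_m)\otimes\delta_t(c_m)\,dt.\]
Since $(\omega\otimes\rho)(y_m)>0$, we have $y_m\notin J'$. So there are closed subgroups $H_m$, and $H_m$-invariant states $\omega_m$ of $B$ and $\rho_m$ of $D$, such that $(\omega_m\otimes\rho_m)(y_m)>0$ and
\begin{equation}\label{eq:kills}
\omega_m(I(H_m,\rho_m))=0.
\end{equation}
By \eqref{eq:translate}, translating both states by the same element of $\T$ preserves \eqref{eq:kills}. We may thus assume that $\omega_m(b_m)>0$ and $\rho_m(c_m)>0$.

After passing to a subsequence, either $H_m$ is a constant group $H$, or $|H_m|\to\infty$, in which case we put $H=\T$. By Lemma~\ref{lma:slice}(2), condition \eqref{eq:kills} is also preserved when $\omega_m$ and $\rho_m$ are replaced by the states of $H_m$-invariant vectors in their GNS spaces. By Lemma~\ref{lma:special}(3), we can therefore arrange that \eqref{eq:kills} holds with
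\[\omega_m\to\omega\circ E_H\qquad\text{and}\qquad\rho_m\to\rho\circ E_H.\]

Let $x\in J_+$, let $\ep>0$, and put $z=(\id\otimes(\rho\circ E_H))(x)\in A^H$. Since $(\id\otimes\rho_m)(x)\to z$ in norm, we have $(z-\ep)_+\in J(H_m,\rho_m)\cap A^H$ for large $m$. Hence
\[\Theta_H(\ideal((z-\ep)_+))\subseteq I(H_m,\rho_m)\cap B^H\]
for large $m$. By \eqref{eq:kills}, $\omega$ vanishes on the left-hand side. As $x$ and $\ep$ vary, these ideals generate $I(H,\rho)$. By Lemma~\ref{lma:slice}(3) and \eqref{eq:mackey}, we have $I(H,\rho)=\ideal(E_H(I(K,\rho)))$. So $\int_H\omega(\beta_h(b))\,dh=0$ for every positive $b\in I(K,\rho)$. This forces $\omega(b)=0$, contrary to the choice of $\omega$. The claim is proved.

Lemma~\ref{lma:slice}(3) and \eqref{eq:mackey} now give $J'(H,\rho)=I(H,\rho)$ for special $\rho$ and all $H$. For general $\rho$, choose special states $\rho_i$ whose kernels on $D^H$ are exactly the primitive ideals containing the kernel of $\rho|_{D^H}$. By Lemma~\ref{lma:slice}(2), the slice at $(H,\rho)$ is the supremum of the slices at $(H,\rho_i)$, both for $J$ and for $J'$. So $\Theta(J)=J'$ satisfies \eqref{eq:transport}.

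By Lemma~\ref{lma:slice}(4), this equation determines $\Theta(J)$, the map $\Theta$ preserves order, and the same construction for $(\Theta_H^{-1})$ gives its inverse. Parts (1) and (4) of that lemma show that $\Theta r_*=r_*\Theta$.
\end{proof}

\begin{rem}
For $\varphi\in\cP$, the definition of $J'$ shows that $\varphi_*\le\Theta$ whenever $\varphi(I)\subseteq\Theta_H(I)$ for all $H$ and all ideals $I$ of $A^H$. The converse follows by taking $D=C(\T/H)$. So for the circle, the groups in Theorem~\ref{thm:Oinf} are also defined in terms of the subgroup invariant alone. If all the algebras $A^H$ are simple, the condition is vacuous and $KK^\T(\Theta;A,B)=KK^\T(A,B)$.
\end{rem}

We can now prove the main result.

\begin{thm}\label{thm:circle}
Let $\alpha$ and $\beta$ be circle actions on separable nuclear $C^*$-algebras $A$ and $B$. Then $\alpha\otimes\id_{\Ot\otimes\K}$ and $\beta\otimes\id_{\Ot\otimes\K}$ are cocycle conjugate if and only if there are $(\T\times\Z)$-equivariant homeomorphisms $\Prim(A\rtimes_\alpha H)\to\Prim(B\rtimes_\beta H)$, for all closed $H\subseteq\T$, which are compatible with induction of ideals.

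If $A$ and $B$ are unital, then $\alpha\otimes\id_{\Ot}$ and $\beta\otimes\id_{\Ot}$ are conjugate if and only if such homeomorphisms can be chosen to carry $I_A$ to $I_B$.
\end{thm}
\begin{proof}
Necessity is clear. Conversely, the homeomorphisms give an isomorphism between the subgroup invariants of $A\otimes\K_\T$ and $B\otimes\K_\T$. By Theorem~\ref{thm:extend}, we obtain an isomorphism $L_A\to L_B$ which equals $\Theta_\T$ for $D=\C$. Now apply Corollary~\ref{cor:O2}.
\end{proof}

\begin{cor}\label{cor:aut}
Let $\varphi$ and $\psi$ be automorphisms of separable nuclear $C^*$-algebras $A$ and $B$. Then $\varphi\otimes\id_{\Ot\otimes\K}$ and $\psi\otimes\id_{\Ot\otimes\K}$ are outer conjugate if and only if there are $(\T\times\Z)$-equivariant homeomorphisms
\[\Prim(A\rtimes_\varphi n\Z)\to\Prim(B\rtimes_\psi n\Z),\qquad n\ge0,\]
which are compatible with restriction of ideals.
\end{cor}
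\begin{proof}
The canonical unitary of $A\rtimes_\varphi\Z$ has degree one for the dual action, so $(A\rtimes_\varphi\Z)\otimes\K$ is $\T$-stable. Its fixed point algebras are $(A\rtimes_\varphi H^\perp)\otimes\K$. Two automorphisms are outer conjugate if and only if their dual actions are conjugate. Apply Theorems~\ref{thm:extend} and~\ref{thm:O2}.
\end{proof}

A circle action on a separable unital algebra has the \emph{Rokhlin property} if and only if there is a central sequence of unitaries $v_n$ with $\alpha_t(v_n)=tv_n$ for all $t$; see \cite[Section~2]{Gar}.

\begin{cor}\label{cor:Rok}
Let $\alpha$ be a circle action on a separable, unital, nuclear $C^*$-algebra $A$. Then $\alpha\otimes\id_{\Ot}$ has the Rokhlin property if and only if the dual action on $\Prim(A\rtimes_\alpha H)$ is trivial for every closed subgroup $H\subseteq\T$.
\end{cor}
\begin{proof}
Put $C=A\otimes\Ot\otimes\K_\T$, and take $u\in M(C)$ of degree one. If the $v_n$ are Rokhlin unitaries, then $\Ad u$ is the limit of conjugation by the invariant unitaries $u(v_n^*\otimes1)$. So it fixes every ideal of every $C^H$.

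Conversely, suppose that $\Ad u$ fixes all these ideals. By Lemma~\ref{lma:slice}(4), it induces the identity on $L_C$. By Theorem~\ref{thm:O2}, there are invariant unitaries $w_n$ with $\Ad w_n\to\Ad u$. The unitaries $w_n^*u$ have degree one and asymptotically commute with $C$. Compress them to the invariant corner $A\otimes\Ot$ and take polar parts.
\end{proof}

We conclude with two examples showing that the full group and the nontrivial finite subgroups are both needed.

\begin{eg}
Let $\vartheta$ be irrational, and give $A_\vartheta=C(\T)\rtimes_\vartheta\Z$ the dual action. For finite $H$, the algebra $A_\vartheta^H$ is simple, so these subgroups carry no information about $\vartheta$. For $H=\T$, the primitive ideal space is a circle on which $\Z$ acts by rotation by $\vartheta$. After tensoring with $\id_{\Ot}$, the actions for $\vartheta$ and $\vartheta'$ are therefore conjugate if and only if $\vartheta'\equiv\pm\vartheta$ modulo $1$.
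\end{eg}

\begin{eg}
For $\gamma=e^{\pm2\pi i/3}$, Connes \cite{Con} constructed an automorphism $\varphi$ of $M_{3^\infty}$ of outer period $3$, with $\varphi^3=\Ad w$ and $\varphi(w)=\gamma w$. Give $A=M_{3^\infty}\rtimes_\varphi\Z$ the dual action, and put $z=w^*u^3$. The algebra $A^\T$ is simple. The center of $A$ is $C^*(z^3)$, and $\Prim(A)\cong\T/\Z_9$ with the trivial action of $\Z$. So the data for the trivial subgroup and for $\T$ do not depend on $\gamma$.

However, $A^{\Z_3}=M_{3^\infty}\otimes C^*(z)$ and $uzu^*=\bar\gamma z$. Thus $\Z$ acts on the circle $\Prim(A^{\Z_3})$ by a rotation which determines $\gamma$, and every $\T$-equivariant homeomorphism of this circle is itself a rotation. The two actions remain distinct after tensoring with $\id_{\Ot}$. By Corollary~\ref{cor:Rok}, neither acquires the Rokhlin property, although both have simple crossed products.
\end{eg}

\end{document}
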